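\documentclass{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\Q_\ell}
\newcommand{\cO}{\mathcal{O}}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\dv}{div}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[lem]{Remark}

\begin{document}

\title{Counterexamples to the Beilinson--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Tate class of degree $n$ on a smooth variety $U$ over a finitely generated field is a Galois invariant element of $H^n(\bar U,\Ql(n))$. The Beilinson--Tate conjecture predicts that these classes come from algebraic $K$-theory. We show that it is false, already for $K_2$ of an affine surface, over every finitely generated field that is neither finite nor global. Over such a field, it fails in each degree $n\geq3$ on some open subset of every smooth variety of dimension at least $n$. We also determine exactly which smooth projective varieties have, after a finite extension, an open subset with a Tate class that does not lift to continuous \'etale cohomology.
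\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

This paper is about the analogue of the Tate conjecture for open varieties. Let $U$ be a smooth variety over a finitely generated field $k$, and let $\ell$ be a prime invertible in $k$. Write $T^n(U)$ for the Galois invariants in $H^n(\bar U,\Ql(n))$. The Beilinson--Tate conjecture in degree $n$ says that the cycle map
\[
\CH^n(U,n)\otimes\Ql\longrightarrow T^n(U)
\]
is surjective. For $n=1$, this asks that invariant classes come from units, and it follows from the Mordell--Weil theorem. The next case is known as Beilinson's Tate conjecture for $K_2$, and it is usually stated for the Chern class map $K_2(U)\otimes\Ql\to T^2(U)$.

Beilinson \cite{beilinson} proposed a Hodge-theoretic statement of this kind for all degrees and twists, and Jannsen \cite{jannsenbook} studied its $\ell$-adic form. Jannsen also found counterexamples over large fields in degree $2j-1$ and twist $j\geq2$, using cycles in the kernel of the Abel--Jacobi map. These do not touch the case where the degree equals the twist, and the conjecture was retained in that case. It has been proved for general open complete intersections by Asakura and Saito \cite{asakurasaito}, and for semiabelian varieties and products of curves by Arapura and Kumar \cite{arapurakumar}. Asakura and Sato \cite{asakurasato} studied it for open elliptic surfaces.

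We disprove the conjecture. For instance, over $k=\Q(s)$, take the surface
\[
U=\{(x,y,z)\in\A^3\ |\ y^2+y=x^3-x,\quad xz+(s-1)y+s\neq0\}.
\]
Then $T^2(U)$ is one-dimensional, while the map from $K_2(U)$ is zero. By Theorem \ref{surface}, there is such a surface over every finitely generated field that is neither finite nor global, in any characteristic. The obstruction is that the Tate class does not lift to the continuous \'etale cohomology of $U$. We detect this by taking two residues: one along a curve in $U$, and one at a valuation of $k$.

The failure is not special to these surfaces. Over the same fields, every smooth variety of dimension $d$ has an open subset on which the conjecture fails in any given degree $3\leq n\leq d$ (Lemma \ref{higher}). In degree two, the same is true, after a finite extension, for every smooth projective variety with $d\geq2$ and nonzero first Betti number. Theorem \ref{classification} shows that these are all of the cases in which the obstruction occurs.

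\begin{rmk}
We do not decide the conjecture over finite or global fields, or its weaker form in which $U$ is replaced by its generic point. Our classes become symbols on a smaller open set. Over a number field, the construction shows that the conjecture for $K_2$ implies a conjecture of Bloch on $SK_1$ of curves; see Remark \ref{bloch}.
\end{rmk}

The idea of testing such a conjecture against the kernel of a regulator is due to Jannsen. In the Hodge setting it was developed by de Jeu and Lewis \cite{dejeulewis} and by Chatzistamatiou \cite{chatzistamatiou}. The element of the kernel that lies behind our examples is classical. It is a Mennicke symbol \cite{bms} on an affine curve, or in other terms a symbol $\{P,a\}$ of Kato and Somekawa \cite{somekawa}.

\section{Preliminaries}\label{preliminaries}

Throughout, $k$ is a finitely generated field with separable closure $\bar k$ and absolute Galois group $G_k$, and $\ell$ is any prime invertible in $k$. Varieties are quasi-projective and geometrically connected, and $\bar U$ denotes $U_{\bar k}$. We write $H^i(\bar U,j)$ for \'etale cohomology with coefficients in $\Ql(j)$. We write $H^i(U,j)$ for the continuous \'etale cohomology of $U$ with coefficients in $\Z_\ell(j)$, tensored with $\Q$. By \cite{jannsen}, there is a Hochschild--Serre spectral sequence
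\begin{equation}\label{HS}
E_2^{p,q}=H^p(G_k,H^q(\bar U,j))\implies H^{p+q}(U,j).
\end{equation}
A unit $u$ on $U$ has a Kummer class $(u)\in H^1(U,1)$.

Let $U$ be smooth. A \textbf{Tate class} of degree $n$ is an element of $T^n(U)=H^n(\bar U,n)^{G_k}$. It is \textbf{arithmetic} if it lies in the image of $H^n(U,n)$. It is \textbf{exotic} if its image in $T^n(U_K)$ is not arithmetic for any finitely generated extension $K/k$. The cycle map on $\CH^n(U,n)$ and the Chern class map on $K_n(U)$ both factor through $H^n(U,n)$. So an exotic class contradicts the conjecture over $k$ and over all of its finitely generated extensions.

If $D\subset U$ is a smooth divisor with complement $V$, there is a Gysin sequence
\[
H^{i-2}(D,j-1)\to H^i(U,j)\to H^i(V,j)\xrightarrow{\partial_D}H^{i-1}(D,j-1)\to H^{i+1}(U,j),
\]
and likewise over $\bar k$. The \textbf{residue} $\partial_D$ comes from a morphism of complexes of sheaves, so it induces a morphism between the spectral sequences \eqref{HS} for $V$ and $D$, with $q$ shifted by one. In particular, residues of arithmetic classes are arithmetic. If $D=\dv(f)$ and $c\in H^i(U,j)$, then $\partial_D((f)\cup c)=\pm c|_D$. Signs will play no role.

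For an abelian variety $A$ over $k$ with rational Tate module $V_\ell A$, we denote the Kummer map by
\[
\delta:A(k)\otimes\Ql\to H^1(G_k,V_\ell A).
\]
The group $A(k)$ is finitely generated \cite{langneron}. Hence $\delta$ is injective and $(V_\ell A)^{G_k}=0$. For a smooth projective variety $X$, its \textbf{Picard variety} is $(\Pic^0_X)_{\mathrm{red}}$. The following description of $H^1$ is standard (see \cite[\S9]{jannsenbook}).

\begin{lem}\label{H1}
Let $X$ be a smooth projective variety with Picard variety $A$, and let $V$ be the complement of a finite union of geometrically irreducible divisors. Let $\Lambda$ be the group of divisors supported on $X\smallsetminus V$ whose class lies in $A(k)$. The residues give an exact sequence of $G_k$-modules
\[
0\to V_\ell A\to H^1(\bar V,1)\to\Lambda\otimes\Ql\to0,
\]
whose connecting map sends $D\in\Lambda$ to $\pm\delta([D])$.
\end{lem}
\begin{proof}
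We have $H^1(\bar X,1)=V_\ell A$, and $\NS(\bar X)\otimes\Ql$ injects into $H^2(\bar X,1)$. So this is the localization sequence. Given $D\in\Lambda$, choose compatible points $Q_r\in A(\bar k)$ with $\ell^rQ_r=[D]$. Represent them by divisors $D_r$, and choose functions $g_r$ with $\dv(g_r)=D-\ell^rD_r$. The Kummer classes of the $g_r$ modulo $\ell^r$ define a lift of $D$. Its coboundary is, up to sign, the cocycle $\sigma\mapsto(\sigma Q_r-Q_r)_r$.
\end{proof}

We call a discrete valuation $v$ of $k$ \textbf{admissible} if it is trivial on the prime field and its residue field $\kappa$ is infinite and finitely generated. An admissible valuation extends, up to scaling, to an admissible valuation of any finitely generated extension of $k$. To see this, take a Gauss extension followed by a finite one.

\begin{ex}\label{valuations}
Suppose that $k$ is neither finite nor global. Then $k$ is the function field of a smooth integral scheme $S$ of finite type over the prime field. The dimension of $S$ is at least one in characteristic zero, and at least two in positive characteristic. Thus every prime divisor of $S$ gives an admissible valuation. By first shrinking $S$, we may ensure that a given abelian variety over $k$ has good reduction at this valuation.
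\end{ex}

\begin{lem}\label{local}
Let $v$ be an admissible valuation with decomposition group $G_v\subseteq G_k$.
\begin{enumerate}[(a)]
\item For each finite-dimensional $\ell$-adic representation $M$ of $G_k$ that is unramified at $v$, there is a linear map
\[
r_v:H^1(G_k,M(1))\to M^{G_v},
\]
natural in $M$. For $M=\Ql$ and $a\in k^\times$, it sends $(a)$ to $v(a)$.
\item Let $A$ be an abelian variety with good reduction at $v$, and let $P\in A(k)$. Then $V_\ell A$ is unramified at $v$, and $\delta(P)$ vanishes on the inertia group. If the reduction of $P$ has infinite order, then $\delta(P)$ is nonzero in $H^1(G_v,V_\ell A)$.
\end{enumerate}
\end{lem}
\begin{proof}
The maximal pro-$\ell$ quotient of the inertia group $I$ is $\Z_\ell(1)$. For (a), take the restriction map to
\[
H^1(I,M(1))^{G_v}=\operatorname{Hom}(\Z_\ell(1),M(1))^{G_v}=M^{G_v}.
\]
For (b), multiplication by $\ell^r$ is finite \'etale on the abelian scheme extending $A$, and $P$ extends to a section. So $\delta(P)|_{G_v}$ is inflated from the Kummer class in $H^1(G_\kappa,V_\ell A)$ of the reduction of $P$. Inflation is injective on $H^1$, and the Kummer map over $\kappa$ is injective because $\kappa$ is finitely generated.
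\end{proof}

\section{Classes of Degree Two}\label{degreetwo}

Let $X$ be a smooth projective variety over $k$ with Picard variety $A$. Suppose that we are given an open subset $U\subset X$, functions $f,w\in\cO(U)$, a point $P\in A(k)$, and a constant $a\in k^\times$, subject to the following conditions.
\begin{enumerate}[(i)]
\item The components of $X\smallsetminus U$ are geometrically irreducible divisors. Their span in $\Pic(X)\otimes\Q$ injects into $\NS(\bar X)\otimes\Q$.
\item The divisor of $f$ on $U$ is $F+F'$, where $F$ and $F'$ are disjoint, smooth, nonempty, and geometrically connected.
\item The point $P$ is the class of a line bundle on $X$ whose restriction to $U$ equals $[F]$ in $\Pic(U)\otimes\Q$.
\item The function $w$ is a unit on $U$, with $w|_F=a$ and $w|_{F'}=1$.
\end{enumerate}
Put $V=U\smallsetminus(F\cup F')$, and consider the symbol
\[
\alpha=(f)\cup(w)\in H^2(V,2).
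\]
By (ii) and (iv), its residues are
\begin{equation}\label{residues}
\partial_F\alpha=\pm(a),\qquad\partial_{F'}\alpha=0.
\end{equation}
A constant residue is invisible over $\bar k$, and this is the source of our Tate class.

\begin{lem}\label{existence}
The image of $\alpha$ in $H^2(\bar V,2)$ is the restriction of a unique class $\tau\in H^2(\bar U,2)$, and $\tau$ is a Tate class.
\end{lem}
\begin{proof}
Consider the Gysin sequence
\[
H^0(\bar F\sqcup\bar F',1)\to H^2(\bar U,2)\to H^2(\bar V,2)\to H^1(\bar F\sqcup\bar F',1).
\]
The last map kills $\alpha$ by \eqref{residues}, since $a$ is an $\ell^r$-th power in $\bar k$ for all $r$. The class of $F$ in $H^2(\bar U,1)$ is zero by (iii), and then so is that of $F'$ by (ii). Hence the first map is zero. This gives existence and uniqueness, and uniqueness implies that $\tau$ is invariant.
\end{proof}

\begin{lem}\label{obstruction}
Suppose that there is an admissible valuation $v$ such that $v(a)\neq0$, the abelian variety $A$ has good reduction at $v$, and the reduction of $P$ has infinite order. Then $\tau$ is exotic.
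\end{lem}
\begin{proof}
All of the hypotheses persist under finitely generated extensions of $k$. So it is enough to show that $\tau$ is not arithmetic.

We first study the representation $M=H^1(\bar V,1)$, using the sequence of Lemma \ref{H1}. Let $D\in\Lambda$ have multiplicities $b$ and $b'$ along $F$ and $F'$. By (ii) and (iii), the class $[D]-(b-b')P$ vanishes in $\Pic(U)\otimes\Q$, and so it lies in the span of the components of $X\smallsetminus U$. It also vanishes in $\NS(\bar X)\otimes\Q$. By (i), we get
\[
[D]=(b-b')P\quad\text{in }A(k)\otimes\Q.
\]
The connecting map of Lemma \ref{H1} therefore sends $D$ to $\pm(b-b')\delta(P)$.

Now apply Lemma \ref{local}(b). The connecting map vanishes after restriction to inertia, so $M$ is unramified at $v$. On the other hand, $\delta(P)$ is nonzero on $G_v$, and the connecting map for $G_v$ kills the image of $M^{G_v}$. Hence
\begin{equation}\label{equal}
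\partial_Fm=\partial_{F'}m\quad\text{in $\Ql$, for all }m\in M^{G_v}.
\end{equation}

Suppose that $\beta\in H^2(U,2)$ lifts $\tau$, and put $\gamma=\alpha-\beta|_V$. This class vanishes on $\bar V$, so by \eqref{HS} it determines an element
\[
[\gamma]\in E_\infty^{1,1}\subseteq E_2^{1,1}=H^1(G_k,M(1)).
\]
Since $\beta$ is defined on $U$, the classes $\gamma$ and $\alpha$ have the same residues along $F$ and $F'$. In the spectral sequences for $F$ and $F'$, the term $E_2^{1,0}=H^1(G_k,\Ql(1))$ injects into $H^1(F,1)$ and $H^1(F',1)$. Thus \eqref{residues} shows that the two residue maps $M\to\Ql$ send $[\gamma]$ to $\pm(a)$ and $0$, respectively.

By Lemma \ref{local}(a), the element $m=r_v([\gamma])\in M^{G_v}$ satisfies $\partial_Fm=\pm v(a)$ and $\partial_{F'}m=0$. As $v(a)\neq0$, this contradicts \eqref{equal}.
\end{proof}

All of these conditions can be met on the product of an elliptic curve and a line.

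\begin{thm}\label{surface}
Let $k$ be a finitely generated field that is neither finite nor global. There is a smooth affine surface $U$ over $k$ with the following property. For every prime $\ell$ invertible in $k$ and every finitely generated extension $K/k$, the space $T^2(U_K)$ is one-dimensional and has no nonzero arithmetic class. In particular, the maps from $K_2(U_K)$ and $\CH^2(U_K,2)$ to $T^2(U_K)$ are zero.
\end{thm}
\begin{proof}
Choose an admissible valuation $v$, with residue field $\kappa$ and uniformizer $a$.

There is an elliptic curve over $\kappa$ with a point of infinite order. In characteristic zero, take the point $(0,0)$ on $y^2+y=x^3-x$. In characteristic $p$, the field $\kappa$ contains a copy of $\F_p(u)$. Choose an elliptic curve $E_0$ over $\F_p$, and identify $\F_p(u)$ with the function field of $E_0/\{\pm1\}$. The generic point of $E_0$ then gives a rational point of infinite order on the quadratic twist of $E_0$ by $\F_p(E_0)/\F_p(u)$.

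Move the point to $(0,0)$, and lift the coefficients of a Weierstrass equation to the valuation ring. We obtain an elliptic curve
\begin{equation}\label{cubic}
E:\quad y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x
\end{equation}
over $k$ with good reduction, on which $P=(0,0)$ has reduction of infinite order. Since $-P=(0,-a_3)$ is different from $P$, we have $a_3\neq0$. Let $O$ be the origin of $E$, let $C=E\smallsetminus\{O\}$, and let $z$ be the coordinate on $\A^1$. Define
\begin{equation}\label{w}
w=xz+\frac{a-1}{a_3}\,y+a,\qquad\Gamma=\{w=0\}\subset C\times\A^1,
\end{equation}
and take $U=(C\times\A^1)\smallsetminus\Gamma$ inside $X=E\times\PP^1$. The Picard variety of $X$ is $E$.

Let $f=x$. Its divisor on $C\times\A^1$ is the sum of $F=\{P\}\times\A^1$ and $F'=\{-P\}\times\A^1$. We have $w|_F=a$ and $w|_{F'}=1$, so both lines lie in $U$, and (ii) and (iv) hold. Condition (iii) holds for the pullback of $\cO_E(P-O)$. Solving $w=0$ for $z$ shows that
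\[
\Gamma\cong E\smallsetminus\{O,P,-P\}.
\]
The components of $X\smallsetminus U$ are $\{O\}\times\PP^1$, $E\times\{\infty\}$, and the closure of $\Gamma$. The first two are independent in $\NS(\bar X)$, and the divisor of $w$ expresses the third in terms of them in $\Pic(X)$. This proves (i). By Lemmas \ref{existence} and \ref{obstruction}, $U$ has an exotic class of degree two.

It remains to see that $\dim T^2(U_K)\leq1$. The cohomology of $\bar C\times\A^1$ vanishes in degrees two and three, so the residue gives $H^2(\bar U,2)\cong H^1(\bar\Gamma,1)$. Apply Lemma \ref{H1} to $\Gamma\subset E$ over $K$. Since $(V_\ell E)^{G_K}=0$, the invariants of $H^1(\bar\Gamma,1)$ inject into the kernel of the connecting map. Here $\Lambda$ has rank two, and the connecting map is nonzero on $P-O$. So its kernel has dimension at most one.
\end{proof}

\begin{rmk}\label{bloch}
The same surfaces can be described in terms of $K$-theory. For a smooth affine curve $C$ over any finitely generated field $k$, recall that
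\[
SK_1(C)=H^1(C,\mathcal K_2)=\operatorname{coker}\Big(K_2(k(C))\to\bigoplus_{c\in C}k(c)^\times\Big),
\]
where the map is given by the tame symbols at closed points. We claim that the conjecture for $K_2$ of open subsets of $C\times\A^1$ forces $SK_1(C)$ to be torsion. Over number fields, this conclusion was conjectured by Bloch \cite{bloch}.

Let $(c,a)$ be a generator, with $a\in k(c)^\times$. Choose $f\in\cO(C)$ with a simple zero at $c$. Choose $g\in\cO(C)$ equal to $a$ at $c$ and to $1$ at the other zeros of $f$. Put $w=g+zf$, let $\Gamma\subset C\times\A^1$ be its zero set, and let $U$ be the complement. As above, $T^2(U)\cong H^1(\bar\Gamma,1)^{G_k}$, and this group contains $(\cO(\Gamma)^\times/k^\times)\otimes\Ql$. If the conjecture holds for $U$, then $bf^N$ is the tame symbol along $\Gamma$ of an element of $K_2(U)$, for some $b\in k^\times$ and $N\geq1$. Thus $(\Gamma,bf^N)$ is zero in $H^1(C\times\A^1,\mathcal K_2)\cong SK_1(C)$. The symbol $\{w,b\}$ shows that $(\Gamma,b)=0$, and the symbol $\{f,w\}$ shows that $(\Gamma,f)=\pm(c,a)$. Hence $N(c,a)=0$.
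\end{rmk}

\section{Open Subsets of a Given Variety}\label{opensubsets}

We now fix a variety and look for exotic classes on its open subsets. For a smooth projective variety $X$, the answer depends only on its dimension and on its first Betti number $b_1(X)=\dim H^1(\bar X,\Ql)$.

\begin{thm}\label{classification}
Let $k$ be a finitely generated field that is neither finite nor global. Let $X$ be a smooth projective variety of dimension $d$ over $k$, and let $n\geq0$. The following are equivalent.
\begin{enumerate}[(1)]
\item For some finite extension $K/k$, an affine open subset of $X_K$ has an exotic class of degree $n$.
\item For some finitely generated extension $K/k$, an open subset of $X_K$ has a Tate class of degree $n$ that is not arithmetic.
\item Either $3\leq n\leq d$, or else $n=2\leq d$ and $b_1(X)\neq0$.
\end{enumerate}
\end{thm}

We begin with an example in affine space, from which all of the cases with $n\geq3$ will follow.

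\begin{ex}\label{affine}
Regard the function $w$ of \eqref{w} as a polynomial on $\A^3$. Its coefficient of $y$ is a nonzero constant, so $(x,z,w)$ is a system of coordinates. Hence
\[
N=\A^3\smallsetminus\{w=0\}\cong\A^2\times\Gm.
\]
The surface $U$ of Theorem \ref{surface} is the smooth divisor in $N$ cut out by \eqref{cubic}. Let $W=N\smallsetminus U$. The cohomology of $\bar N$ vanishes in degrees three and four, so the residue gives an isomorphism $H^3(\bar W,3)\cong H^2(\bar U,2)$. The preimage of an exotic class is exotic, because residues preserve arithmetic classes. Over $\Q(s)$, this says that the conjecture fails in degree three on the complement in $\A^3$ of the hypersurface
\[
(y^2+y-x^3+x)\,(xz+(s-1)y+s)=0.
\]
\end{ex}

\begin{lem}\label{higher}
Let $k$ be as in Theorem \ref{classification}, and let $3\leq n\leq d$. Every smooth variety of dimension $d$ over $k$ has an affine open subset with an exotic class of degree $n$.
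\end{lem}
\begin{proof}
Suppose that $\tau$ is an exotic class on a smooth variety $W$. Its pullback to $W\times\A^1$ is exotic, since it restricts to $\tau$ on $W\times\{0\}$. If $u$ is the coordinate on $\Gm$, then $\tau\cup(u)$ is an exotic class on $W\times\Gm$, since its residue along $W\times\{0\}$ is $\pm\tau$. Starting from Example \ref{affine}, we get an exotic class $\tau'$ of degree $n$ on the affine open set
\[
W'=W\times\Gm^{n-3}\times\A^{d-n}\subset\A^d.
\]

Let $Y$ be a nonempty affine open subset of the given variety. Noether normalization provides a finite surjection $\pi:Y\to\A^d$, which is flat because both sides are smooth. By \cite[XVII, 6.2.3]{sga4}, there are trace maps $\pi_*\Z/\ell^r\to\Z/\ell^r$, compatible with base change, whose composite with pullback is multiplication by $\deg\pi$. If $\pi^*\tau'$ were arithmetic over some extension of $k$, then so would be its trace $(\deg\pi)\tau'$. Thus $\pi^*\tau'$ is an exotic class on the affine variety $\pi^{-1}(W')$.
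\end{proof}

In the proof of the theorem we use Bertini's irreducibility theorem in the following form \cite[Th\'eor\`eme~6.3]{jouanolou}. If a morphism from a geometrically irreducible variety to an affine or projective space has image of dimension at least two, then the preimage of a general hyperplane is geometrically irreducible. As $k$ is infinite, general choices can be made over $k$.

\begin{proof}[Proof of Theorem \ref{classification}]
Clearly (1) implies (2). We first show that (3) implies (1). By Lemma \ref{higher}, we may assume that $n=2\leq d$ and that the Picard variety $A$ of $X$ is nonzero. We will construct the data of Section \ref{degreetwo}.

By Example \ref{valuations}, $A$ has good reduction at some admissible valuation $v$. The residue field $\kappa$ is not algebraic over a finite field. Over the algebraic closure of such a field, every nonzero abelian variety has a point of infinite order \cite[Theorem~10.1]{freyjarden}. After a finite extension of the valued field $k$, the reduction of $A$ has such a point over $\kappa$. By smoothness, the point lifts to the henselization of the valuation ring. So after a further finite extension, we have a point $P\in A(k)$ whose reduction has infinite order. We may also assume that $P$ is the class of a line bundle on $X$, which we denote by the same letter. Let $a$ be a uniformizer.

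Choose a line bundle $L$ such that $L\otimes P$ and $L\otimes P^{-1}$ are very ample. Let $s$ and $s'$ be general sections of these two bundles. Since $d\geq2$, their zero loci $D$ and $D'$ are smooth and geometrically connected, and they meet in codimension two. Consider the sections
\[
h=sr'+s'r\in H^0(X,L^2),\qquad r\in H^0(X,L\otimes P),\quad r'\in H^0(X,L\otimes P^{-1}).
\]
This linear system has base locus $D\cap D'$, and it defines an immersion on $X\smallsetminus D$. Take $h$ general, and let $H$ be its zero set. By Bertini's theorem, $H\smallsetminus(D\cap D')$ is geometrically irreducible. Since $D\cap D'$ has codimension two, so is $H$. Moreover, $H$ contains neither $D$ nor $D'$.

The variety $Y=X\smallsetminus H$ is affine, because $L^2$ is ample. The function $f=ss'/h$ is regular on $Y$, and its divisor is the sum of $F=D\cap Y$ and $F'=D'\cap Y$. These are disjoint, so there is a function $g\in\cO(Y)$ with $g|_F=a$ and $g|_{F'}=1$. Let $u_1,\dots,u_N$ generate the $k$-algebra $\cO(Y)$, and put
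\[
w=g+f\cdot(c_0+c_1u_1+\cdots+c_Nu_N)
\]
for general $c_i\in k$. Then $w|_F=a$ and $w|_{F'}=1$. The zero set $\Gamma$ of $w$ is therefore contained in $Y\smallsetminus(F\cup F')$. There it is the preimage of a general hyperplane under the immersion $(g/f,u_1,\dots,u_N)$, so it is geometrically irreducible.

Take $U=Y\smallsetminus\Gamma$, which is affine. Conditions (ii) and (iv) hold by construction. The bundle $L^2$ is trivial on $U$, and $\cO_U(F)=(L\otimes P)|_U$, which gives (iii). The components of $X\smallsetminus U$ are $H$ and the closure of $\Gamma$. The divisor of $w$ shows that their span in $\Pic(X)\otimes\Q$ is the line through the ample class $L$, which gives (i). Now (1) follows from Lemmas \ref{existence} and \ref{obstruction}.

It remains to show that (2) implies (3). Suppose that (3) fails, so that $n\leq1$, or $n>d$, or $n=2$ and $b_1(X)=0$. Replace $k$ by $K$, and let $\tau$ be a Tate class of degree $n$ on a nonempty open subset $U\subseteq X$. We must show that $\tau$ is arithmetic. By taking traces, we may check this after a finite extension of $k$.

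If $n>d$, then $T^n(U)=0$. Indeed, compactly supported cohomology has nonnegative weights \cite[\S3.3]{deligne}. By Poincar\'e duality, the weights of $H^n(\bar U,\Ql)$ are at most $2d$, and so those of $H^n(\bar U,n)$ are negative.

For the other cases, note that a rational point of a variety $Z$ splits the edge maps $H^p(G_k,\Ql(j))\to H^p(Z,j)$. In the spectral sequence \eqref{HS} for such a $Z$, all differentials into the row $q=0$ must then vanish. We may assume that $U$ has a rational point. This settles the case $n\leq1$. For $n=2$, it leaves only the differential
\[
d_2\tau\in H^2(G_k,H^1(\bar U,2)).
\]

Assume that $b_1(X)=0$. After a finite extension, each divisorial component of $X\smallsetminus U$ has a dense open subset $Z_i$ that is smooth, is geometrically connected, has a rational point, and meets no other component of $X\smallsetminus U$. Since $H^1(\bar X,1)=0$, the residues give an injection $H^1(\bar U,1)\to\bigoplus_i\Ql$. The action of $G_k$ on the target is trivial, so this injection splits. Hence the residue map
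\[
H^2(G_k,H^1(\bar U,2))\to\bigoplus_iH^2(G_k,H^0(\bar Z_i,1))
\]
is injective. It sends $d_2\tau$ to the classes $\pm d_2(\partial_{Z_i}\tau)$. These lie in the row $q=0$ for $Z_i$, so they vanish. Thus $d_2\tau=0$, and $\tau$ is arithmetic.
\end{proof}

\begin{rmk}
The conjecture holds for $n\leq1$, and it is empty for $n>d$. So over the fields of Theorem \ref{classification}, the statement for all open subsets of $X$ over all finite extensions is now decided, except when $n=2$ and $b_1(X)=0$. In that case every Tate class is arithmetic, but we do not know whether it comes from $K_2$.
\end{rmk}

\end{document}
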